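\documentclass[a4paper,10pt]{amsart}
\usepackage[top=0.8in, bottom=0.8in, left=1.25in, right=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\eE}{\mathcal{E}}
\newcommand{\fF}{\mathcal{F}}
\newcommand{\uU}{\mathcal{U}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\tV}{\widetilde{V}}
\newcommand{\ttau}{\tilde{\tau}}
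\newcommand{\hX}{\widehat{X}}
\newcommand{\hG}{\widehat{\Gamma}}
\newcommand{\Hev}{H^{\mathrm{ev}}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Frac}{Frac}

\title{Algebraicity of Gopakumar-Vafa series of 4-fold flopping contractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A flopping contraction of a smooth 3-fold has only finitely many non-zero Gopakumar-Vafa invariants. This fails in dimension four, already for the local surfaces studied by Klemm-Pandharipande and Cao-Kool-Monavari.

We show that finiteness is replaced by algebraicity. For any flopping contraction of a smooth projective 4-fold, the infinite products formed from the genus zero Gopakumar-Vafa type invariants of the exceptional classes are algebraic functions. The Galois group of the Yukawa couplings is a finite group of isometries of the span of the contracted surfaces. We assume nothing about the singularities of the exceptional locus, and no torus action or mirror is needed.

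The proof combines Iritani's blow-up formula, Stokes filtrations, and the rank one case of the $p$-curvature conjecture. We deduce a dichotomy for the growth of the invariants and a constraint on stable pair invariants in all degrees.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{GV and stable pair invariants of Calabi-Yau 4-folds}

Let $X$ be a smooth complex projective 4-fold and $\gamma\in H^4(X,\ZZ)$. For a curve class $\beta$ with $K_X\cdot\beta=0$, write $\GW_{0,\beta}(\gamma)$ for the genus zero Gromov-Witten invariant with the single insertion $\gamma$. Klemm-Pandharipande \cite{KP} removed multiple cover contributions by setting
\[
\GW_{0,\beta}(\gamma)=\sum_{k|\beta}k^{-2}\,n_{0,\beta/k}(\gamma).
\]
For Calabi-Yau 4-folds, Cao-Maulik-Toda \cite{CMT} predicted that the Gopakumar-Vafa type invariants $n_{0,\beta}(\gamma)$ are computed by the invariants $P_{n,\beta}$ of stable pairs with Euler characteristic $n=0,1$:
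\begin{equation}\label{PT}
\sum_{\beta}P_{1,\beta}(\gamma)\,q^\beta\Big/\sum_\beta P_{0,\beta}\,q^\beta=\sum_{\beta>0}n_{0,\beta}(\gamma)\,q^\beta .
\end{equation}
Cao-Kool-Monavari \cite{CKM} tested this on local surfaces in low degree. Karpov-Thimm \cite{KT} recently proved it, with suitable orientations, for all projective Calabi-Yau 4-folds.

The correspondence does not say what kind of function the two sides define. We answer this question for the exceptional classes of an arbitrary flopping contraction.

\subsection{Flopping contractions}

By a \emph{flopping contraction} we mean a birational morphism $f\colon X\to Y$ from a smooth projective variety to a normal projective variety, such that the exceptional locus $\Exc(f)$ has codimension at least two and $K_X$ has degree zero on every contracted curve. The relative Picard number is arbitrary, and the flop of $X$ may be singular. A non-zero effective curve class is \emph{exceptional} if $f$ contracts it.

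We take curve classes up to numerical equivalence. Fix a basis $H_1,\dots,H_m$ of the lattice $N^1(X)$ consisting of ample classes, and put
\[
q^\beta=\prod_i q_i^{H_i\cdot\beta},\qquad \theta_Dq^\beta=(D\cdot\beta)\,q^\beta .
\]

In dimension three, only finitely many exceptional classes have a non-zero Gopakumar-Vafa invariant \cite{Fr,BKL}. In dimension four, fibres of $f$ may contain surfaces, and the invariants may grow exponentially.

\begin{exam}\label{examples}
The two local surfaces of \cite{CKM} with anti-ample line bundles give flopping contractions: pass to the projective completion and contract the zero section. For $\Tot_{\PP^2}(\oO(-1)\oplus\oO(-2))$, the numbers $n_{0,d}([\pt])$ are $-1,1,-1,2,-5,13,\dots$. The formula $\GW_{0,d}([\pt])=\frac{(-1)^d}{2d^2}\binom{2d}{d}$ of \cite{KP} is equivalent to
\[
\prod_{d\geqslant1}(1-q^d)^{d\,n_{0,d}([\pt])}=\tfrac12\big(1+\sqrt{1+4q}\big).
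\]
For $\Tot_{\PP^1\times\PP^1}(\oO(-1,-1)^{\oplus2})$, the corresponding formula gives
\[
1+\sum_{(d_1,d_2)\neq 0}(d_1+d_2)^2\,\GW_{0,(d_1,d_2)}([\pt])\,q_1^{d_1}q_2^{d_2}=\big((1-q_1-q_2)^2-4q_1q_2\big)^{-1/2}.
\]
\end{exam}

These identities come from torus localization. Our main result (Theorem \ref{main}) shows that algebraicity always holds.

\begin{thm}\label{main intro}
Let $f\colon X\to Y$ be a flopping contraction of a smooth projective 4-fold. For every $\gamma\in H^4(X,\ZZ)$ and every divisor $D$, the power series
\[
\Lambda_{D,\gamma}(q):=\prod_{\beta\ \mathrm{exceptional}}(1-q^\beta)^{(D\cdot\beta)\,n_{0,\beta}(\gamma)}
\]
is algebraic over $\QQ(q_1,\dots,q_m)$.
\end{thm}

We also describe the Galois group of the logarithmic derivatives. Let $S_1,\dots,S_e$ be the irreducible surfaces which $f$ contracts to points, and let $P\subseteq H^4(X,\QQ)$ be the span of their classes. The intersection form is positive definite on $P$ by de Cataldo-Migliorini \cite[Thm.~2.4.1]{dCM}. For an ample divisor $H$, consider the Yukawa couplings
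\[
\Phi_\gamma(q):=\int_X\gamma\, H^2+\sum_{\beta\ \mathrm{exceptional}}(H\cdot\beta)^2\,n_{0,\beta}(\gamma)\,\frac{q^\beta}{1-q^\beta}.
\]

\begin{thm}\label{galois intro}
For fixed $H$, the series $\Phi_\gamma$ generate a finite Galois extension of $\CC(q_1,\dots,q_m)$, whose Galois group embeds in the orthogonal group of $P$. If exactly one surface $S$ is contracted to a point, then $\Phi_{[S]}^2$ is a rational function.
\end{thm}

This accounts for the square roots in Example \ref{examples}.

\subsection{Applications}

Exceptional classes span a face of the cone of curves, so \eqref{PT} can be restricted to them. Theorem \ref{main intro} and \cite{KT} therefore give the following.

\begin{cor}
Let $f\colon X\to Y$ be a flopping contraction of a projective Calabi-Yau 4-fold. Write the quotient of stable pair series in \eqref{PT} as $\sum_\beta p_\beta\, q^\beta$. For every divisor $D$, the product of $(1-q^\beta)^{(D\cdot\beta)p_\beta}$ over the exceptional classes is an algebraic function.
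\end{cor}

Algebraicity also rules out any behaviour between finiteness and exponential growth.

\begin{cor}\label{dichotomy}
In Theorem \ref{main intro}, suppose all exceptional classes are multiples of one class $\beta$. Then either $n_{0,d\beta}(\gamma)=0$ for all $d\gg0$, or $\limsup_d|n_{0,d\beta}(\gamma)|^{1/d}>1$.
\end{cor}

\begin{rmk}
Theorem \ref{main intro} is false in dimension five. For $\Tot_{\PP^3}(\oO(-2)^{\oplus2})$, the mirror theorem \cite{Gi} shows that the logarithmic derivative of the analogous product is $-\sum_{d\geqslant1}\binom{2d}{d}^2q^d$, which is transcendental. In dimension four, we prove nothing about genus one invariants or about contractions with exceptional divisors.
\end{rmk}

\subsection{Method and earlier work}

The underlying principle is that a group preserving both a lattice and a definite form is finite. Beukers-Heckman \cite{BH} used it for hypergeometric functions, such as those arising from toric examples. For a general contraction, neither the differential equation nor the lattice is given, and we obtain both by blowing up.

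We construct $\hX\to X$ such that an exceptional divisor is ample over $Y$. Every value of $q$ is then attained near the large radius limit of $\hX$. Iritani's blow-up formula \cite{Ir2} locates the quantum connection of $X$ inside that of $\hX$, and this yields a differential equation with rational coefficients. The centres of the blow-ups have dimension at most two. This allows us to show that the Stokes filtrations of $\hX$ are defined over $\ZZ$, so that the monodromy preserves the Gamma lattice of \cite{Ir1}.

The curve counts of contractions with a prescribed exceptional locus were studied before, for instance for simple flops by Lee-Lin-Wang \cite{LLW} and for local surfaces in \cite{KP,BBG}. McLean \cite{Mc} compared the quantum products of birational Calabi-Yau manifolds without such a restriction. To our knowledge, algebraicity was known only in examples with explicit formulas.

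Several ideas used below are due to others. Splitting a quantum connection by the eigenvalues of the Euler field along a sequence of blow-ups is central to the work of Katzarkov-Kontsevich-Pantev-Yu \cite{KKPY}. Lemma \ref{propagation} is a version of the mutation argument of \cite{GGI,SS}. The auxiliary results of Section \ref{sec:blowups} follow the Riemann-Hilbert picture for blow-ups proposed by Iritani \cite{Ir4}. The computation with Meijer $G$-functions in Lemma \ref{extremal} is in substance that of Shen-Shoemaker \cite{ShS}.

\section{Background}

\subsection{Quantum connections}\label{sec:QC}

We use the conventions of \cite{Ir1,GGI}. Let $V$ be a smooth projective variety of dimension $n$ with a morphism to a projective variety $Y$. Throughout, \emph{we only count genus zero curves which are contracted to points of $Y$}. This amounts to dividing the Novikov ring by an ideal, so the usual formalism applies.

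Write $\tau=\sum_j\tau_j\in\Hev(V)$ with $\tau_j\in H^{2j}(V,\CC)$, and let $\deg$ denote complex degree. The quantum product $\star$ depends on $\tau$ and on Novikov variables $Q$. The quantum connection is
\[
\nabla_\alpha=\partial_\alpha+z^{-1}\alpha\star,\qquad
\nabla_D=\theta_D+z^{-1}D\star,\qquad
\nabla_{z\partial_z}=z\partial_z-z^{-1}\eE\star+\mu .
\]
Here $\theta_DQ^\beta=(D\cdot\beta)Q^\beta$, $\eE=c_1(V)+\sum_j(1-j)\tau_j$, and $\mu=\deg-n/2$. The standard fundamental solution $L=e^{-\tau/z}+O(Q)$ is a power series in $z^{-1}$. The operator $L(z)^{-1}$ is adjoint to $L(-z)$ for the Poincar\'e pairing $(\cdot,\cdot)$, and $L^{-1}1=1+\tau/z+O(z^{-2})$.

By the divisor equation, $\log Q$ can be absorbed into $\tau_1$. Let $\mM_V\subseteq\Hev(V)$ be the interior of the set on which the quantum product converges absolutely at $Q=1$. We call $V$ \emph{convergent} if $\mM_V\neq\varnothing$. The degree in $\tau_{\geqslant2}$ of the coefficient of $Q^\beta$ grows at most linearly in $\beta$. Hence, if $V$ is convergent, $A$ is ample over $Y$, and $C\subseteq \Hev(V)$ is bounded, then
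\begin{equation}\label{domain}
\mM_V-RA\subseteq\mM_V\quad(R\geqslant0),\qquad C-RA\subseteq\mM_V\quad(R\gg0).
\end{equation}
In particular $\mM_V$ is connected. The solution $L$ is holomorphic on $\mM_V\times(\PP^1\setminus 0)$, and also near $Q=0$ for bounded $\tau$.

Let $K(V)$ be topological $K^0$ modulo torsion, with its unimodular Euler pairing $\chi$. Put $\Ch=(2\pi i)^{\deg}\ch$ and let $\hG_V$ be the Gamma class. Each $a\in K(V)_\CC$ gives a flat section
\[
\fs_V(a)=(2\pi)^{-n/2}L\,z^{-\mu}z^{c_1(V)}\hG_V\Ch(a),
\]
and
\begin{equation}\label{euler}
\big(\fs_V(a)(e^{-\pi i}z),\fs_V(b)(z)\big)=\chi(a,b).
\end{equation}
By homogeneity, for $u>0$ the rescaling
\begin{equation}\label{rescale}
Q^\beta\mapsto u^{-c_1(V)\cdot\beta}Q^\beta,\qquad\tau_j\mapsto u^{j-1}\tau_j,\qquad z\mapsto z/u
\end{equation}
takes $\fs_V(a)$ to $u^\mu\fs_V(a)$.

\subsection{Stokes filtrations}\label{sec:stokes}

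For $\tau\in\mM_V$ and $\vartheta\in\RR$, define
\[
\ord_{\tau,\vartheta}(a)=\limsup_{\rho\to0^+}\rho\log\|\fs_V(a)(\tau,\rho e^{i\vartheta})\|,\qquad
\fF_c=\{a\in K(V)_\CC:\ord_{\tau,\vartheta}(a)\leqslant c\}.
\]
For an eigenvalue $v$ of $\eE\star_\tau$, put $c_v(\vartheta)=-\mathrm{Re}(ve^{-i\vartheta})$. We call $\vartheta$ \emph{admissible} if distinct eigenvalues give distinct numbers $c_v(\vartheta)$. We call $\tau$ \emph{generic} if the number of distinct eigenvalues is maximal. We use three standard facts.

\begin{itemize}
\item[(S1)] Over any field of characteristic zero, a decomposition of $\eE\star$ into blocks with disjoint spectra lifts uniquely to a decomposition of $\nabla_{z\partial_z}$ over formal power series in $z$.
\item[(S2)] Fix $\tau$ and an admissible $\vartheta$. The formal decomposition by eigenvalues lifts analytically to a sector slightly wider than $\vartheta-\pi\leqslant\arg z\leqslant\vartheta$. Thus $K(V)_\CC=\bigoplus_vK_v$, where non-zero elements of $K_v$ have order $c_v(\vartheta')$ for all $\vartheta'\in[\vartheta-\pi,\vartheta]$. A formal isomorphism with a sum of regular singular connections twisted by the $e^{-v/z}$ has a unique analytic lift to such a sector \cite{Ba}.
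\item[(S3)] Outside a closed subset of $\mM_V$ which is locally contained in a proper analytic subset, the connection has a Hukuhara-Turrittin decomposition along $z=0$, depending holomorphically on $\tau$. It lifts analytically to small sectors, locally uniformly in $\tau$. The graded pieces of the resulting Stokes filtration are local systems in $(\tau,\vartheta)$, and are canonically the solutions of the formal summands \cite{Ma,Sa}.
\end{itemize}

\begin{defi}
A pair $(\tau,\vartheta)$ is \emph{integral} if every $\fF_c$ is spanned by a sublattice of $K(V)$ on which $\chi$ is unimodular. We say that $V$ has \emph{property} $(\Gamma)$ if it is convergent and all pairs with $\vartheta$ admissible are integral.
\end{defi}

If $V$ is convergent and $\eE\star$ always has a single eigenvalue, then $(\Gamma)$ holds trivially.

\begin{lem}\label{propagation}
Suppose $(\tau,\vartheta)$ is integral for one generic $\tau\in\mM_V$ and one admissible $\vartheta$. Then $V$ has property $(\Gamma)$, and every decomposition in \emph{(S2)} satisfies $K(V)=\bigoplus_v(K_v\cap K(V))$.
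\end{lem}

\begin{proof}
Let $(\tau,\vartheta)$ be any integral pair with $\vartheta$ admissible. If $c_{v'}(\vartheta)<c_v(\vartheta)$, then the left side of \eqref{euler} tends to zero for $a\in K_v$ and $b\in K_{v'}$, so $\chi(K_v,K_{v'})=0$. Hence $K_v$ is the left orthogonal of $\fF_{<c_v}$ in $\fF_{c_v}$. By unimodularity, the lattices $K_v\cap K(V)$ are unimodular and form a semiorthogonal decomposition of $K(V)$. Any sum of some of them is again unimodular. So all admissible directions in $[\vartheta-\pi,\vartheta]$ are integral. Using right orthogonals, the same holds in $[\vartheta,\vartheta+\pi]$, and by iteration for all admissible directions.

The equations $\nabla_\alpha\fs_V(a)=0$ and Gronwall's inequality show that $\ord_{\tau,\vartheta}(a)$ is locally Lipschitz in $\tau$, uniformly in $a\neq0$. Every step of the filtration at $\tau$ is therefore a step of the filtration at all nearby points. For $\tau$ generic and $\vartheta$ admissible, the number of steps is locally constant, so the flag is locally constant. The generic locus is connected, so integrality holds on all of it. It is also dense, so integrality holds at the remaining points.
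\end{proof}

\subsection{Iritani's decomposition}\label{sec:iritani}

Let $\varphi\colon\tV\to V$ be the blow-up along a smooth connected subvariety $\iota\colon Z\hookrightarrow V$ of codimension $r\geqslant2$, with normal bundle $N$. Let $\jmath\colon E\hookrightarrow\tV$ be the exceptional divisor, $\pi\colon E\to Z$ the projection, and $p=-[E]$. Write the Novikov monomials of $\tV$ as $Q^{\varphi_*d}\fq^{p\cdot d}$ and those of $Z$ as $Q^{\iota_*d}$. For the $r-1$ integers $k$ with $-(r-1)\leqslant2k+1<r-1$, put
\[
u_k=e^{-(2k+1)\pi i/(r-1)}\,\fq^{1/(r-1)}.
\]
A superscript $\circ$ denotes the value at $Q=\ttau=0$, where $\ttau\in\Hev(\tV)$ is the parameter of $\tV$.

\begin{thm}[{\cite[Thm.~5.18, Sect.~5.8]{Ir2}, see also \cite{Ir3}}]\label{iritani}
There exist an invertible change of variables $\ttau\mapsto(\tau,(\varsigma_k)_k)$ and an isomorphism $\Psi=(\Psi_V,(\Psi_k)_k)$ from the quantum connection of $\tV$ at $\ttau$ to the direct sum $B$ of the quantum connections of $V$ at $\tau$ and of $Z$ at the points $\varsigma_k-c_1(N)\log u_k$. They are homogeneous formal power series in $Q,\ttau$, whose coefficients are polynomials in $z$ and $\fq^{\pm1/(2r-2)}$. The map $\Psi$ preserves the pairings $(\alpha(-z),\alpha'(z))$. For some constants $\kappa_k\neq0$, we have
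\begin{align*}
\tau^\circ&=O(\fq^{-1}),&\Psi_V^\circ(\varphi^*\alpha)&=\alpha+O(\fq^{-1}),\\
\varsigma_k^\circ&=(r-1)u_k+O(u_k^{-1}),&\Psi_k^\circ(\jmath_*\pi^*\gamma)&=\kappa_k\,u_k^{1-r/2}\big(\gamma+O(u_k^{-1})\big).
\end{align*}
If $\iota^*\alpha=0$, then $\tau^\circ\alpha=0$ and $\Psi^\circ(\varphi^*\alpha)=(\alpha,0)$.
\end{thm}

We have absorbed Iritani's constants $h_{Z,j}$ into $\log u_k$. By homogeneity, $\tau^\circ\in H^{\geqslant4}(V)$. Put $M=L_{\tV}(L_{\tV}^\circ)^{-1}$ and $M_B=L_B(L_B^\circ)^{-1}$. Their Taylor coefficients are polynomials in $z^{-1}$, and
\begin{equation}\label{birkhoff}
\Psi M=M_B\Psi^\circ,
\end{equation}
because both sides solve the same equations in $(Q,\ttau)$ with the same initial value. This is a formal Birkhoff factorization, so it determines $M$ and $\Psi$ as power series in $(Q,\tau-\tau^\circ,\varsigma_k-\varsigma_k^\circ)$.

\section{Blow-ups}\label{sec:blowups}

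We keep the notation of Section \ref{sec:iritani}. For $b\in K(Z)$, put $b^{(k)}=\jmath_*(\pi^*b\otimes\oO_E(k))$. Orlov's theorem, in the form given in \cite{BFR}, yields a semiorthogonal decomposition
\begin{equation}\label{orlov}
K(\tV)=\bigoplus_{k<0}K(Z)^{(k)}\oplus\varphi^*K(V)\oplus\bigoplus_{k\geqslant0}K(Z)^{(k)}
\end{equation}
with unimodular summands.

\subsection{The extremal limit}

Set $Q=\ttau=0$ and $\fq=1$. The eigenvalues of $\eE\star$ are $0$ and the $(r-1)u_k$. Fix a small $\vartheta>0$ such that $\vartheta$ and $\vartheta\pm\pi/2$ are admissible. By (S2), $\Psi^\circ$ has unique analytic lifts $\Psi^\circ_\pm$ to two sectors $\Sigma_\pm$ of opening slightly more than $\pi$, centred at $\vartheta$ and $\vartheta+\pi$. By uniqueness, these lifts commute with multiplication by divisor classes from $V$, since $\Psi^\circ$ does. Define a linear isomorphism
\[
T\colon K(\tV)_\CC\to K(V)_\CC\oplus\bigoplus_kK(Z)_\CC\quad\text{by}\quad\Psi^\circ_+\fs_{\tV}(a)=\fs_B(Ta).
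\]
In the direction $\vartheta$, the summands of the target have distinct orders.

\begin{lem}\label{extremal}
Modulo summands of lower order, $T(\varphi^*b)$ equals $b\in K(V)$, and $T(b^{(k)})$ equals $\kappa_k'b$ in the $k$-th copy of $K(Z)_\CC$, for some constants $\kappa'_k\neq0$.
\end{lem}

\begin{proof}
Let $\fq>0$ vary. By \eqref{rescale}, the limit $z\to0$ is equivalent to $\fq\to\infty$ with $z$ fixed. Let $n_1,\dots,n_r$ be the Chern roots of $N$. Only curves in fibres of $\pi$ contribute, so the equivariant mirror theorem for $\oO_{\PP^{r-1}}(-1)$ applies fibrewise \cite{Gi,ShS}. At the parameter $p\log\fq$, and for $0\leqslant l\leqslant r-2$, it gives
\begin{align*}
L^{-1}\varphi^*\alpha'&=\varphi^*\alpha'\sum_{d\geqslant0}\fq^{d+p/z}\frac{\prod_{\nu=0}^{d-1}(-p-\nu z)}{\prod_i\prod_{\nu=1}^d(p+n_i+\nu z)},\\
L^{-1}\jmath_*(p^l\pi^*\gamma)&=\jmath_*\Big(\pi^*\gamma\sum_{d\geqslant0}\fq^{d+p/z}\frac{(p+dz)^l\prod_{\nu=1}^{d}(-p-\nu z)}{\prod_i\prod_{\nu=1}^d(p+n_i+\nu z)}\Big).
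\end{align*}
In the first line, the factor $-p$ in the terms with $d\geqslant1$ stands for $\jmath_*$.

Put $x=\fq/z^{r-1}$. Expanding in the nilpotent classes $n_i$, define
\[
\mathcal{R}[g]=\sum_{d\geqslant0}\Res_{s=-d}\ g(s)\,x^{-s}\,\Gamma(-s)\prod_i\Gamma(s+n_i).
\]
For $\alpha=\varphi^*\alpha'$, let $g_\alpha=1$ and $\gamma=\iota^*\alpha'$. For $\alpha=\jmath_*(p^l\pi^*\gamma)$, let $g_\alpha=-s^{l+1}$. For $a=\varphi^*b$, let $g_a=1$, and for $a=b^{(k)}$, let $g_a=e^{2\pi iks}(1-e^{2\pi is})$. We claim that
\begin{equation}\label{MB}
(2\pi z)^{n/2}z^{-\deg\alpha}\big(\fs_{\tV}(a),\alpha\big)=\delta+\int_Z\gamma\,z^{c_1(V)}\hG_Z\Ch(b)\,\mathcal{R}[g_\alpha g_a],
\end{equation}
where $\delta=\int_V\alpha'z^{c_1(V)}\hG_V\Ch(b)$ if both $a$ and $\alpha$ are pulled back, and $\delta=0$ otherwise.

To see this, move $L$ across the pairing and put $s=p-d$ in the $d$-th term. We have $c_1(\tV)=\varphi^*c_1(V)+(r-1)p$ and
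\[
\hG_{\tV}|_E=\hG_Z\,\Gamma(1-p)\prod_i\Gamma(1+p+n_i),\qquad\pi_*h(p)=\Res_{p=0}\frac{h(p)}{\prod_i(p+n_i)}.
\]
These identities turn every term supported on $E$ into the stated residue. The only other term is the one with $d=0$ when $a$ and $\alpha$ are both pulled back. For it, note that $\varphi_*(x^{-p}\hG_{\tV})-\hG_V$ is the push-forward of $\hG_Z$ times a universal expression in the $n_i$ \cite[Sect.~15.4]{Fu}. We compute that expression by torus localization for the blow-up of $\CC^r$. The $r$ fixed points upstairs give the residues of $x^{-s}\Gamma(-s)\prod_i\Gamma(s+n_i)$ at $s=-n_i$, and subtracting the contribution of the origin gives the residue at $s=0$. This proves \eqref{MB}.

For $a=\varphi^*b$, the sum $\mathcal{R}[g_\alpha]$ is a Mellin-Barnes integral along $\mathrm{Re}\,s=\frac12$, so it is $O(x^{-1/2})$. Thus $a$ has order at most zero, and $\delta$ is the leading term of \eqref{MB}.

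For $a=b^{(k)}$, we use $\Gamma(-s)(1-e^{2\pi is})=2\pi i\,e^{\pi is}/\Gamma(1+s)$. It shows that $\mathcal{R}[g_a]$ is $2\pi i$ times the Meijer function $G^{r,0}_{1,r}(y\,|\,1;n_1,\dots,n_r)$ at $y=(u_k/z)^{r-1}$. Since $\vartheta$ is small, $|\arg y|<(r-\frac12)\pi$. In this range, Barnes' asymptotic expansion \cite[Sect.~5.7]{Lu} gives
\[
\mathcal{R}[g_a]=\mathrm{const}\cdot e^{-(r-1)u_k/z}\,(u_k/z)^{c_1(N)-r/2}\big(1+O(u_k^{-1})\big),
\]
with a non-zero constant. The factor $g_\alpha$ is obtained by differentiating in $\log x$. So the order of $a$ is at most that of the $k$-th summand. For $\alpha=\jmath_*\pi^*\gamma$, the leading term of $(\fs_{\tV}(a),\alpha)$ is a non-zero constant times $u_k^{1-r/2}(\fs_Z(b),\gamma)$, with $\fs_Z$ taken at the parameter $(r-1)u_k-c_1(N)\log u_k$.

In both cases, let $b'$ be the component of $Ta$ in the summand in question. As $\Psi^\circ$ preserves pairings, $(\fs_{\tV}(a),\alpha)$ is asymptotic to $(\fs_B(b'),\Psi^\circ(-z)\alpha)$. Comparing leading terms by means of Theorem \ref{iritani} gives $b'=b$ in the first case and $b'=\kappa'_kb$ in the second.
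\end{proof}

\subsection{Analytic decomposition}

\begin{prop}\label{RH}
Suppose $V$ and $Z$ are convergent.
\begin{enumerate}
\item The variety $\tV$ is convergent. At $\fq=1$, the change of variables of Theorem \ref{iritani} converges near $Q=\ttau=0$. For $z$ in a small sector around the direction $\vartheta$, there is a holomorphic isomorphism $\Psi_+$ with asymptotic expansion $\Psi$ such that $\Psi_+\fs_{\tV}(a)=\fs_B(Ta)$.
\item If $Z$ has property $(\Gamma)$, then $\tV$ has property $(\Gamma)$ if and only if $V$ does.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Take $\sigma=(Q,\tau-\tau^\circ,\varsigma_k-\varsigma_k^\circ)$ as independent variables. Then $M_B$ is holomorphic for small $\sigma$ and $z\in\PP^1\setminus0$, and $M_B=1$ at $\sigma=0$. On the two components of $\Sigma_+\cap\Sigma_-$, we have $\Psi_+^\circ(\Psi_-^\circ)^{-1}=1+O(e^{-3c/|z|})$ for some $c>0$.

On each summand of $B$, the operator $\eE\star$ at $\sigma=0$ is a scalar plus a nilpotent. For a suitable norm and small $\sigma$, it is therefore as close to that scalar as we like. Integrating the $z$-equation radially gives $M_B^{\pm1}=O(e^{c/|z|})$, uniformly for small $\sigma$. Hence $G_\pm:=(\Psi^\circ_\pm)^{-1}M_B\Psi_\pm^\circ$ satisfy
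\[
G_+G_-^{-1}=1+O(e^{-c/|z|})\quad\text{on }\Sigma_+\cap\Sigma_-.
\]

Patch $G_+$ and $G_-$ by a partition of unity in $\arg z$, and interpolate to the identity across a fixed annulus. For small $\sigma$, this gives a smooth invertible matrix function $G$ on $\PP^1\setminus0$. It is holomorphic in $\sigma$, and equals $1$ near $z=\infty$ and at $\sigma=0$. By the last estimate, $\Omega=(\bar\partial G)G^{-1}$ extends smoothly to $\PP^1$, vanishes to infinite order at $z=0$, and tends to zero with $\sigma$. The Cauchy transform and a Neumann series give a smooth invertible solution $U$ on $\PP^1$ of
\[
\bar\partial U=\Omega U,\qquad U(\infty)=1,
\]
which is holomorphic in $\sigma$. Its Taylor series $\widehat U$ at $z=0$ does not involve $\bar z$.

The function $M'=U^{-1}G$ is holomorphic on $\PP^1\setminus0$ and equals $1$ at infinity. Its Taylor coefficients in $\sigma$ grow at most polynomially as $z\to0$, because those of $M_B$ do. So they are polynomials in $z^{-1}$. Taking asymptotic expansions gives $\Psi^\circ\widehat UM'=M_B\Psi^\circ$. By uniqueness in \eqref{birkhoff}, $M'=M$ and $\Psi^\circ\widehat U=\Psi$.

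In particular $M$ converges. The formulas $M^{-1}1=1+\ttau/z+O(z^{-2})$ and $\alpha\star=-z(\partial_\alpha M)M^{-1}$ show that the change of variables and the quantum product of $\tV$ converge. Near the ray $\arg z=\vartheta$, put $\Psi_+=\Psi_+^\circ U$. Then $\Psi_+M=M_B\Psi^\circ_+$. Since $\Psi_+^\circ$ commutes with $e^{-\log Q/z}$, this gives $\Psi_+\fs_{\tV}(a)=\fs_B(Ta)$.

(2) The change of variables is a local isomorphism. So we can choose a small $\sigma$ at which the parameters of $\tV$, $V$ and $Z$ are all generic and $\vartheta$ is admissible. By (1), $T$ preserves orders. The orders occurring in different summands of $B$ lie in disjoint intervals. By Lemma \ref{extremal}, each step of the filtration of $K(\tV)_\CC$ is thus the sum of some full summands of \eqref{orlov} and one step of the filtration of $V$ or $Z$, placed in one further summand. Every step for $V$ occurs in this way. The Gram matrix of $\chi$ on such a sum is block triangular, so the pair for $\tV$ is integral if and only if the pair for $V$ is. Now apply Lemma \ref{propagation}.
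\end{proof}

\subsection{Curves and surfaces}

\begin{cor}\label{surfaces}
Every smooth projective $V\to Y$ with $\dim V\leqslant2$ has property $(\Gamma)$.
\end{cor}

\begin{proof}
If $K_V$ is nef over $Y$, the virtual dimensions of unpointed moduli spaces of non-constant maps are negative. The product is then classical, and $(\Gamma)$ is trivial. For $\PP^1$ and $\PP^2$ over a point, convergence is classical \cite{DI}, and $(\Gamma)$ follows from Gamma conjecture II for projective spaces \cite[Thm.~5.0.1]{GGI} and Lemma \ref{propagation}.

Next let $V=\PP^1\times C$ for a curve $C$, and suppose only fibres over $C$ contribute. Only the fibre class itself has non-zero invariants, so $V$ is convergent. The class of a fibre generates a nilpotent ideal with two-dimensional quotient, so $\eE\star$ has at most two eigenvalues. For $\tau\in H^2(\PP^1)$, the connection is the tensor product of that of $\PP^1$ with a classical one. So Lemma \ref{propagation} applies.

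The genus zero invariants of a surface occur among those of its blow-up at a point \cite{Hu}. Hence convergence descends under such a blow-up, and by Proposition \ref{RH}, property $(\Gamma)$ passes in both directions. By the minimal model program over $Y$, every surface is connected to one of the cases above by blowing points up and down over $Y$.
\end{proof}

\section{Invariants}

From now on, $f\colon X\to Y$ is a flopping contraction of a 4-fold and $H$ is an ample divisor on $X$. For exceptional $\beta$, define $n_\beta\in H^4(X,\QQ)$ by $(\gamma,n_\beta)=n_{0,\beta}(\gamma)$. The numbers $n_{0,\beta}(\gamma)$ are integers by Ionel-Parker \cite[Thm.~9.2]{IP} or Chou \cite{Ch}.\footnote{These results are stated for semipositive $X$, which includes Calabi-Yau 4-folds. Semipositivity enters only through the classes of components of stable maps of class $\beta$; in \cite{IP}, one takes the almost complex structure close to the given one. Here all such classes are exceptional, so $c_1(X)$ vanishes on them.} Put
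\[
W=\sum_\beta n_\beta\sum_{k\geqslant1}k^{-2}q^{k\beta},\qquad\Phi=H^2+\theta_H^2W,
\]
so that $\Phi_\gamma=(\gamma,\Phi)$. By the dimension axiom, $W$ determines the quantum product of $X$. For $t\in H^2(X,\CC)$ and $q^\beta=e^{t\cdot\beta}$, we have
\begin{equation}\label{J}
J(t,z):=L_X(t,z)^{-1}1=e^{t/z}\big(1+z^{-2}W(q)+z^{-3}W_3(q)+z^{-4}W_4(q)\big),
\end{equation}
where $W_j$ takes values in $H^{2j}(X)$ and $W_j(0)=0$.

Give $z^kH^{2j}(X)$ the \emph{weight} $k+j$. Since $c_1(X)$ vanishes on exceptional classes,
\begin{equation}\label{weight}
e^{-\tau_0/z}L_X(\tau,z)^{-1}=L_X(\tau_1,z)^{-1}+(\text{terms raising the weight}),
\end{equation}
and this expression is a polynomial in $z^{-1}$. For the same reason, $\tau_0$ is the only eigenvalue of $\eE\star_\tau$.

\subsection{A tower of blow-ups}

\begin{lem}\label{tower}
There is a composition $\varphi\colon\hX=X_\ell\to\dots\to X_0=X$ of blow-ups along smooth connected centres lying over $\Exc(f)$, and a $\varphi$-exceptional $\QQ$-divisor $A$ on $\hX$ which is ample over $Y$.
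\end{lem}

\begin{proof}
For a sufficiently ample divisor $D$ on $Y$, the base ideal of $|f^*D-H|$ is cosupported in $\Exc(f)$. Principalize it by blow-ups. The resulting divisor $E'$ is $\varphi$-exceptional, because $\Exc(f)$ contains no divisor, and $\varphi^*(f^*D-H)-E'$ is nef. Moreover, $\varphi^*H-E''$ is ample for some exceptional $\QQ$-divisor $E''$. Adding the two shows that $A=-E'-E''$ is ample over $Y$.
\end{proof}

The centres have dimension at most two. Let $r_k$, $E_k$, $\fq_k$ be the codimension, exceptional divisor and Novikov variable of the $k$-th blow-up. Starting from an ample real class $\omega_0$ on $X$, choose $w_1>\dots>w_\ell>0$ successively so small that
\[
\omega_{k-1}-w_kc_1(X_{k-1})\quad\text{and}\quad\omega_k:=\omega_{k-1}-(r_k-1)w_kE_k
\]
are ample on $X_{k-1}$ and $X_k$. We may assume $\omega_\ell$ is injective on $N_1(\hX)_\QQ$. Let $\mathbb{K}$ be the field of complex series in the monomials $q^\beta\prod_k\fq_k^{d_k}$, with rational exponents, which have finitely many terms below each $\omega_\ell$-degree. It contains the fraction field $\mathbb{F}$ of the Novikov ring of $\hX$ over $Y$.

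\begin{prop}\label{composite}
The decompositions of Theorem \ref{iritani} can be composed along the tower in the following two ways.
\begin{enumerate}
\item They can be composed over $\mathbb{K}[[z]]$, at $\ttau=0$.
\item Suppose $X$ is convergent. Then $\hX$ has property $(\Gamma)$, and the maps $\Psi_+$ of Proposition \ref{RH} can be composed on an open set $\uU\subseteq\mM_{\hX}$. This set contains $\omega_\ell\log\varepsilon$ for all small $\varepsilon>0$, and is invariant under translation by $i\varphi^*N^1(X)_\RR$.
\end{enumerate}
In both cases, let $\tau$ be the parameter of the summand belonging to $X$, and let $\Theta$ be the map to that summand. Then $\tau_0=\ttau_0$, $\tau_1=\varphi_*\ttau_1$, and the $H^0$-component of $\Theta(1)$ is $1$. On the other summands, $\tau_0$ is not an eigenvalue of $\eE\star$.
\end{prop}

\begin{proof}
We first prove the three identities, one blow-up at a time. The pull-back $\mathfrak{a}$ of $H^{\geqslant6}(X)$ is an ideal in $\Hev(X_k)$. By general position, its elements are represented by cycles disjoint from the preimage of $\Exc(f)$. So they restrict to zero on the centres, and $L$ acts on them classically. For $\alpha\in\mathfrak{a}$, equation \eqref{birkhoff} gives $\Psi(e^{-\ttau/z}\alpha)=(e^{-\tau/z}\alpha,0)$. Hence $\Psi(\alpha)=(e^{(\ttau-\tau)/z}\alpha,0)$. As $\Psi$ has no pole at $z=0$, the classes $\tau$ and $\ttau$ act in the same way on $\mathfrak{a}$, and $\Psi(\alpha)=(\alpha,0)$. Poincar\'e duality gives the identities for $\tau_0$ and $\tau_1$. Pairing $\Theta(1)$ with the point class gives the third.

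(1) Put $v_k=\fq_k^{1/(r_k-1)}$, which has valuation $w_k$. Let $\tau^{(k)}$ be the parameter of $X_k$, with $\tau^{(\ell)}=0$. After the rescaling \eqref{rescale} by $v_k$, the $k$-th decomposition is given by power series in
\begin{equation}\label{small}
Q^\beta v_k^{-c_1(X_{k-1})\cdot\beta}\quad\text{and}\quad v_k^{j-1}\tau^{(k)}_j .
\end{equation}
The former have positive valuations, tending to infinity with $\beta$, by the choice of $w_k$. Suppose the latter have positive valuation. Then the series converge in $\mathbb{K}$. Moreover $\tau_0^{(k-1)}=0$, the valuation of $\tau_1^{(k-1)}$ is positive, and that of $v_k^{j-1}\tau_j^{(k-1)}$ is non-negative for $j\geqslant2$. Since $w_{k-1}>w_k$, the hypothesis holds at the next step. The eigenvalues on the summands belonging to the $k$-th centre have valuation $w_k$, so they are non-zero.

(2) The variety $X$ has property $(\Gamma)$, since $\eE\star$ has one eigenvalue. So does every $X_k$, by Proposition \ref{RH} and Corollary \ref{surfaces}. Substitute $\varepsilon^{\omega_\ell\cdot d}$ for the Novikov monomial of each class $d$. The induction in (1) shows that the quantities \eqref{small} tend to zero with $\varepsilon$. So Proposition \ref{RH} applies at every step after rescaling, with one common $\vartheta$. These conditions are open, and they involve the Novikov variables of $X$ only through their absolute values.
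\end{proof}

\subsection{A differential equation}

For a multi-index $\mathbf{a}$, write $\theta^{\mathbf{a}}=\prod_i\theta_{H_i}^{a_i}$.

\begin{prop}\label{gram}
For all $\mathbf{a},\mathbf{b}$, the power series $(\theta^{\mathbf{a}}\Phi,\theta^{\mathbf{b}}\Phi)$ is a rational function of $q$.
\end{prop}

\begin{proof}
We work over $\mathbb{K}$ as in Proposition \ref{composite}(1). Let $\Pi$ be the projector onto the summand belonging to $X$. Modulo $z$, it is the spectral projector onto the generalized kernel of $c_1(\hX)\star$. By (S1), $\Pi$ is defined over $\mathbb{F}[[z]]$. Put
\[
\xi_{\mathbf{a}}=\Pi\Big(\prod_i\nabla_{\varphi^*H_i}^{a_i}\nabla_{\varphi^*H}^2\,1\Big).
\]
Then $(\xi_{\mathbf{a}}(-z),\xi_{\mathbf{b}}(z))$ lies in $\mathbb{F}((z))$.

We compute this pairing on $X$. The map $L_X^{-1}\Theta$ preserves pairings on the image of $\Pi$, and it turns $\nabla_{\varphi^*D}$ into $\theta_D+D/z$. By Proposition \ref{composite}, \eqref{J} and \eqref{weight},
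\[
L_X^{-1}\Theta(1)=1+z^{-2}W+z^{-3}W_3+z^{-4}W_4+(\text{terms of positive weight}).
\]
So $L_X^{-1}\Theta(\xi_{\mathbf{a}})$ has no terms of negative weight, and its weight zero part is $z^{-2}\theta^{\mathbf{a}}\Phi$ modulo $H^{\geqslant6}(X)$. The coefficient of $z^{-4}$ in the pairing is therefore $g=(\theta^{\mathbf{a}}\Phi,\theta^{\mathbf{b}}\Phi)$. Hence $g\in\mathbb{F}\cap\QQ[[q]]$.

Write $gh=h'$ with $h\neq0$ and $h'$ in the Novikov ring of $\hX$ over $Y$. Fixing the exponents of all $\fq_k$ fixes the degree with respect to $A$. By Lemma \ref{tower}, only finitely many contracted effective classes have a given $A$-degree. So the coefficient of each monomial in the $\fq_k$, in $h$ or $h'$, is a polynomial in $q$. Since $g$ does not involve the $\fq_k$, it is the quotient of two such coefficients.
\end{proof}

\begin{lem}\label{pure}
For all but finitely many exceptional $\beta$, we have $n_\beta\in P$.
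\end{lem}

\begin{proof}
Apply the M\"obius inversion defining $n_\beta$ to the cycles $\mathrm{ev}_*[\overline M_{0,1}(X,\beta)]^{\mathrm{vir}}$. This represents $n_\beta$ by a combination of the two-dimensional components of $\Exc(f)$. Each component is either one of the $S_i$ or maps onto a curve in $Y$.

The coefficients of the components of the second kind can be read off on the preimage $X'$ of a general hyperplane section of $Y$. This is a smooth 3-fold with a flopping contraction. Its normal bundle is trivial near each fibre, so the virtual classes restrict to those of $X'$. The restricted cycle is thus a sum of exceptional 1-cycles weighted by the Gopakumar-Vafa invariants of $X'$. Only finitely many of these are non-zero, because a neighbourhood of the exceptional curves deforms to one containing only finitely many disjoint $(-1,-1)$-curves \cite{Fr,BKL}.
\end{proof}

Let $\Phi^P$ be the orthogonal projection of $\Phi$ to $P$. By Lemma \ref{pure}, $\Phi-\Phi^P$ is rational, so Proposition \ref{gram} also holds for $\Phi^P$. Let $P'\subseteq P$ be the $\QQ$-span of the Taylor coefficients of $\Phi^P$. If $P'=0$, then $\Phi$ is rational, and Theorem \ref{galois intro} is trivial. So assume $P'\neq0$.

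By the Wronskian criterion, the derivatives $\theta^{\mathbf{a}}\Phi^P$ span $P'\otimes\Frac\QQ[[q]]$. Choose a basis among them which includes $\Phi^P$. Let $\mathsf{F}$ be the square matrix with these columns, written in a basis of $P'$.

\begin{prop}\label{ODE}
The matrix $\mathsf{F}$ converges near $q=0$, and $X$ is convergent. Moreover, $\mathsf{F}$ is a fundamental solution of an algebraic flat connection with regular singularities on the complement of a hypersurface $\Delta\subset(\CC^*)^m$. Its monodromy acts on $P'_\CC$ by isometries.
\end{prop}

\begin{proof}
Let $\mathsf{g}$ be the matrix of the intersection form on $P'$, which is definite. By Proposition \ref{gram}, the matrices $\mathsf{F}^t\mathsf{g}\mathsf{F}$ and $\mathsf{F}^t\mathsf{g}\,\theta_{H_i}\mathsf{F}$ are rational, and the first is invertible. Hence $\theta_{H_i}\mathsf{F}=\mathsf{F}\mathsf{A}_i$ with $\mathsf{A}_i$ defined over $\QQ(q)$.

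By integrality of the $n_{0,\beta}(\gamma)$, the matrix $\mathsf{F}$ can be reduced modulo almost every prime $p$, and its determinant stays non-zero. So the $p$-curvature vanishes for almost all $p$. By Katz's theorem \cite[Thm.~13.0]{Ka}, the connection has regular singularities.

The restriction of $\mathsf{F}$ to a general line through the origin is a formal solution of a regular singular equation, so it converges. A power series which converges on an open set of lines through the origin is convergent, by Hartogs' theorem. Thus $\mathsf{F}$, $\Phi$ and $W$ converge, and so $X$ is convergent. Continuation along a loop replaces $\mathsf{F}$ by $C\mathsf{F}$ for a constant matrix $C$. Since $\mathsf{F}^t\mathsf{g}\mathsf{F}$ is single valued, $C$ is an isometry.
\end{proof}

\subsection{Monodromy}

For $a\in K(X)$, define the period
\[
\varpi_a(t)=\int_XJ(t,-1)\,\hG_X\Ch(a).
\]
We regard it as a function on $\uU$ by setting $t=\varphi_*\ttau_1$. Let $\mM^\circ\subseteq\mM_{\hX}$ be the connected dense open set of generic points at which (S3) holds.

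\begin{prop}\label{lattice}
Along any path in $\mM^\circ$ with both ends in $\uU$, the function $\varpi_a$ continues analytically to $\varpi_b$ for some $b\in K(X)$.
\end{prop}

\begin{proof}
On $\uU$, the generalized eigenspace of $\eE\star$ for the eigenvalue $\ttau_0$ gives the formal summand belonging to $X$. By \eqref{weight}, this summand is regular singular up to the factor $e^{-\ttau_0/z}$. The exponential factors in (S3) are holomorphic in $\ttau$. So on all of $\mM^\circ$, the summand for the eigenvalue $\ttau_0$ has the same rank and is again regular singular up to this factor.

Let $\mathcal{G}$ be the corresponding graded piece of the Stokes filtration, a local system on $\mM^\circ\times\RR$. In an admissible direction, its fibre is $\fF_c/\fF_{<c}$ with $c=c_{\ttau_0}(\vartheta)$. A local section $s$ of $\mathcal{G}$ determines an asymptotic expansion of $e^{\ttau_0/z}(s,1)$ in powers of $z$ and $\log z$, with coefficients holomorphic in $\ttau$. Let $\varpi(s)$ be the coefficient of $(2\pi z)^{-2}(\log z)^0$. Then parallel transport of $s$ gives the analytic continuation of $\varpi(s)$.

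Since $\hX$ has property $(\Gamma)$, the image of $K(\hX)\cap\fF_c$ is a lattice in $\fF_c/\fF_{<c}$. It is locally constant as long as the direction is admissible. To cross a non-admissible direction, fix $\ttau$ and choose a sector as in (S2) containing that direction in its interior. By Lemma \ref{propagation}, the lattices on both sides are the images of the same group $K_{\ttau_0}\cap K(\hX)$. So they form a local system $\mathcal{G}_\ZZ\subset\mathcal{G}$.

It remains to identify these objects over $\uU$, in the direction $\vartheta$ used in Proposition \ref{composite}. By Lemma \ref{extremal} and Proposition \ref{RH}, the composite decomposition sends $\fs_{\hX}(\varphi^*a)$ to $\fs_X(a)$ plus sections of lower order. By \eqref{orlov}, the map $a\mapsto\varphi^*a$ identifies $K(X)$ with the fibre of $\mathcal{G}_\ZZ$. Proposition \ref{composite} and \eqref{weight} give
\begin{align*}
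e^{\ttau_0/z}\big(\fs_{\hX}(\varphi^*a),1\big)&\sim e^{\tau_0/z}\big(\fs_X(a),\Theta(-z)1\big)\\
&=(2\pi z)^{-2}\Big(\int_XJ(t,-1)\,z^{c_1(X)}\hG_X\Ch(a)+O(z\log^4z)\Big).
\end{align*}
So $\varpi(\varphi^*a)=\varpi_a$, and the proposition follows.
\end{proof}

\begin{prop}\label{finite}
The monodromy group of Proposition \ref{ODE} is finite and preserves $P'$.
\end{prop}

\begin{proof}
Choose $\ttau\in\uU\cap\mM^\circ$ whose image $q_0\in(\CC^*)^m$ is close to the origin and lies outside $\Delta$. Let $t_0=\varphi_*\ttau_1$. A loop in $(\CC^*)^m\setminus\Delta$ based at $q_0$ lifts to a path $t_0+\eta(s)$, where $\eta(s)\in N^1(X)_\CC$, $\eta(0)=0$ and $\eta(1)$ is imaginary.

We lift it further to $\mM_{\hX}$, using the divisor $A$ of Lemma \ref{tower}. Move from $\ttau$ to $\ttau-RA$, follow $\ttau-RA+\varphi^*\eta(s)$, and then move back to $\ttau+\varphi^*\eta(1)\in\uU$. For $R\gg0$, this path lies in $\mM_{\hX}$ by \eqref{domain}. It maps to the given loop because $\varphi_*A=0$. After a small perturbation it lies in $\mM^\circ$.

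Let $\partial_H$ denote the derivative in $t$ in the direction $H$. By \eqref{J},
\begin{equation}\label{second}
\partial_H^2\varpi_b=\int_Xe^{-t}\big(\Phi(q)+\Phi'(q)\big)\hG_X\Ch(b),
\end{equation}
where $\Phi'$ takes values in $H^{\geqslant6}(X)$ and $\Phi'(0)=0$. For $a=[\oO_{S_i}]$, this gives $\partial_H^2\varpi_a=(2\pi i)^2([S_i],\Phi^P)$. Let $C$ be the monodromy of the loop. By Propositions \ref{ODE} and \ref{lattice}, there is a class $b\in K(X)$ such that
\[
(2\pi i)^2\,([S_i],C\Phi^P)=\partial_H^2\varpi_b
\]
on an open subset of $H^2(X,\CC)$.

The left side is a power series in $q$. The right side is a power series in $q$ whose coefficients are polynomials in $t$. Its constant term $\int_Xe^{-t}H^2\,\hG_X\Ch(b)$ must therefore be independent of $t$. The quadratic part in $t$ shows that $b$ has rank zero. The linear part then gives $H^2c_1(b)=0$, so $c_1(b)=0$ in rational cohomology by hard Lefschetz. Now \eqref{second} becomes
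\[
([S_i],C\Phi^P)=(\ch_2(b),\Phi).
\]
The series $(\ch_2(b),\Phi)$ with $b\in K(X)$ form a finitely generated subgroup of $\QQ[[q]]$, which does not depend on the loop.

By the definition of $P'$, the map $\gamma\mapsto(\gamma,\Phi^P)$ is injective on $P'_\CC$, and the preimage of $\QQ[[q]]$ is $P'$. Let $\gamma_i$ be the orthogonal projection of $[S_i]$ to $P'$. We have shown that all the vectors $C^{-1}\gamma_i$ lie in one finitely generated subgroup of $P'$. They have the same length as $\gamma_i$, and the form is positive definite. So the orbit of $\gamma_i$ is finite and contained in $P'$. Since the $\gamma_i$ span $P'$, the proposition follows.
\end{proof}

\subsection{Main theorem}

\begin{proof}[Proof of Theorem \ref{galois intro}]
By Propositions \ref{ODE} and \ref{finite}, $\mathsf{F}$ solves a connection with regular singularities and finite monodromy. Its entries therefore generate a finite Galois extension of $\CC(q)$ whose Galois group is the monodromy group \cite{De}. This group acts faithfully on the span of the components of $\Phi^P$, so these components generate the extension. As $\Phi-\Phi^P$ is rational, the $\Phi_\gamma$ generate it too. The group lies in $\mathrm{O}(P')\subseteq\mathrm{O}(P)$. If $P$ is spanned by $[S]$, it acts on $\Phi_{[S]}$ by signs.
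\end{proof}

To pass from $\Phi$ to the products, we use the rank one case of Grothendieck's $p$-curvature conjecture. It is due to D.~V.~and G.~V.~Chudnovsky \cite{CC}; see \cite{An,Bo} for bases of any dimension. It states that an integrable connection of rank one on a smooth variety over a number field has algebraic solutions if almost all of its $p$-curvatures vanish.

\begin{thm}\label{main}
Let $f\colon X\to Y$ be a flopping contraction of a smooth projective 4-fold. For every $\gamma\in H^4(X,\ZZ)$ and every divisor $D$, the series $\Lambda_{D,\gamma}$ is algebraic over $\QQ(q_1,\dots,q_m)$.
\end{thm}

\begin{proof}
We have $\log\Lambda_{D,\gamma}=-\theta_D(\gamma,W)$. Hence
\[
\eta:=d\log\Lambda_{D,\gamma}=-\sum_i\theta_{H_i}\theta_D(\gamma,W)\,\frac{dq_i}{q_i}.
\]
The operators $\theta_{H_i}\theta_D$ are rational linear combinations of operators $\theta_H^2$ with $H$ ample. By Theorem \ref{galois intro}, the series $\theta_{H_i}\theta_D(\gamma,W)$ are algebraic over $\CC(q)$. They have rational coefficients, so they are algebraic over $\QQ(q)$.

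Together with the $q_i$, they generate a subfield of $\Frac\QQ[[q]]$. It is the function field of a smooth, geometrically irreducible variety over $\QQ$, which we may take to be \'etale over $(\mathbb{G}_m)^m$ and to carry the integrable connection $d-\eta$. For almost all $p$, the function field of its reduction modulo $p$ embeds in $\Frac\mathbb{F}_p[[q]]$. Since $\Lambda_{D,\gamma}$ has integer coefficients and constant term $1$, its reduction is a non-zero solution in that field. So the $p$-curvature vanishes for almost all $p$, and $\Lambda_{D,\gamma}$ is algebraic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dichotomy}]
Write $n_d=n_{0,d\beta}(\gamma)$ and $y=q^\beta$, and suppose $\limsup_d|n_d|^{1/d}\leqslant1$. The series
\[
\sum_kc_ky^k=\sum_dd^2n_d\,\frac{y^d}{1-y^d}
\]
is algebraic, has integer coefficients, and converges in the unit disc. By Fatou's theorem it is rational, with poles at roots of unity. By Theorem \ref{main}, it is $y$ times the logarithmic derivative of an algebraic function, so these poles are simple. Hence the $c_k$ are bounded. M\"obius inversion of $c_k=\sum_{d|k}d^2n_d$ gives $d^2n_d=O(d)$. As $n_d$ is an integer, it vanishes for $d\gg0$.
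\end{proof}

\end{document}
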